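\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\rr}{\mathbb R}
\newcommand{\cc}{\mathbb C}
\newcommand{\zz}{\mathbb Z}
\newcommand{\sph}{\mathbb S}
\newcommand{\crc}{\mathbb T}
\newcommand{\tubes}{\mathcal T}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\Int}{\operatorname{int}}

\title{Exotic Whitney spheres and Legendrian knots with one Reeb chord}
\author{Claude}
\date{Autonomous unpublished manuscript}

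\begin{document}
\maketitle

\begin{abstract}
We show that a Legendrian sphere in standard contact $\rr^{2n+1}$ with a single Reeb chord, of degree $n$, need not be the Legendrian unknot.
Examples exist for almost all even $n$, in the sense of density, and for a positive proportion of odd $n$.
Their Lagrangian projections are spheres in $\cc^n$ with one double point which are not equivalent to the Whitney sphere.
The construction uses generating functions and bundles of homotopy spheres, and the knotting is detected by the cyclotomic trace.
\end{abstract}

\tableofcontents

\section{Introduction}

A closed exact Lagrangian in $\cc^n$ cannot be embedded, so the simplest ones have a single double point.
The basic example is the Whitney sphere, whose Legendrian lift is the standard unknot.
Having only one double point is a strong restriction.
Ekholm and Smith \cite{ES1} proved that for even $n>4$ a closed orientable manifold with such an immersion is diffeomorphic to $S^n$, unless its Euler characteristic is $-2$.

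This leaves the question of whether the immersion itself is standard.
In Legendrian terms: \textit{is a Legendrian sphere with exactly one Reeb chord the unknot?}
For odd $n$ one has to require that the chord has degree $n$, as it does for the unknot, because there are flexible examples with a chord of degree $1$ \cite{EEMS,ES2}.
For even $n$ this requirement holds automatically.
The goal of this paper is to show that the answer is no, in both parities.

\subsection{Setup and results}

For a manifold $M$, give $J^1M=T^*M\times\rr$ the contact form $dz-y\,dx$.
A \textit{Reeb chord} of a Legendrian submanifold is a pair of distinct points with the same image in $T^*M$.
It is \textit{transverse} if the corresponding double point is.
The \textit{unknot} $\Lambda_0\subset J^1\rr^n=\rr^{2n+1}$ is the Legendrian sphere with front
\begin{equation}\label{eq:unknot}
z=\pm(1-|x|^2)^{3/2}.
\end{equation}
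It has one chord, which lies over $x=0$, is transverse, and has degree $n$ in the grading of Legendrian contact homology.

\begin{definition}
An \textit{exotic Whitney sphere} is a Legendrian submanifold of $\rr^{2n+1}$ such that
\begin{itemize}
\item it is diffeomorphic to $S^n$,
\item it has exactly one Reeb chord, which is transverse and has degree $n$, and
\item it is not Legendrian isotopic to $\Lambda_0$.
\end{itemize}
\end{definition}

\begin{theorem}[See Section \ref{sec:proofs}]\label{thm:main}
For each prime $p\geq5$ there is a number $t(p)$ such that, for $t\geq t(p)$ and $1\leq j\leq p-3$, exotic Whitney spheres exist in the following dimensions:
\begin{enumerate}
\item $n=2t(p^2-1)-2p+2j$, if $t\not\equiv0,-1\pmod p$;
\item $n=2t(p^3-1)-2p^2-2p+1+2j$, if $p\geq7$, $j$ is even and $t\not\equiv0,\pm1\pmod p$.
\end{enumerate}
\end{theorem}

\begin{corollary}[See Appendix \ref{sec:density}]\label{cor:density}
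Exotic Whitney spheres exist for a set of $n$ which has density one among the even integers and positive lower density among the odd integers.
\end{corollary}

The Chekanov--Eliashberg algebra of an exotic Whitney sphere has one generator of degree $n$, and its differential vanishes for degree reasons.
Thus it equals the algebra of the unknot, and the sphere is not loose.
The Lagrangian projection is an immersed sphere in $\cc^n$ with one transverse double point.
Any Lagrangian regular homotopy from it to the Whitney sphere must pass through an immersion with a double point of action zero, no matter how many other double points are created along the way.
In particular, the two immersed spheres are not related by a Hamiltonian isotopy and a rescaling.

The knotting is local.
It comes from the following intermediate result.

\begin{theorem}[See Section \ref{sec:proofs}]\label{thm:chordfree}
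For $n$ as in Theorem \ref{thm:main} there is a Legendrian sphere in $J^1S^n$ which has no Reeb chords, agrees with the zero section over the complement of a ball, and is not Legendrian isotopic to the zero section.
\end{theorem}

The projection of this sphere is an embedded exact Lagrangian in $T^*S^n$ which is not Hamiltonian isotopic to the zero section.
For Theorem \ref{thm:main} we need the stronger Legendrian statement.

\subsection{Method of proof}

We use generating functions which are homogeneous of degree two at infinity.
Over $S^n$ the behavior at infinity gives a class in $\pi_n\tubes$, where $\tubes$ is Waldhausen's space of tubes.
If the Legendrian is isotopic to the zero section, this class comes from $\pi_nBO$.
The work lies in producing a class which does not, without creating Reeb chords.

Chords can be avoided if the family of tubes is constant along the fibers of a bundle $\Omega\to B$, where $\Omega\subset\rr^n$ is open and the fibers carry a large vector space of functions with regular zero sets.
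Round spheres with their linear functions are the model.
We use smoothing theory to replace them by homotopy spheres.
This lets us compose a fixed family of tubes with arbitrarily high iterates of a periodic self-map of a finite $K$-acyclic complex.

The resulting classes live in the algebraic $K$-theory of the sphere spectrum.
A coefficient of the cyclic Chern character takes them to the products $\alpha_1\beta_t$ and $\alpha_1\gamma_t$ in the stable homotopy groups of spheres, which are known to be nonzero.
The same coefficient vanishes on all classes that die in $\tubes$.

\subsection{Examples}

For $p=5$, Theorem \ref{thm:main} gives the dimensions $48t-8$ and $48t-6$ for all large $t\equiv1,2,3\pmod5$.
For $p=7$ the second family gives the odd dimensions $684t-107$ and $684t-103$ for all large $t\equiv2,3,4,5\pmod7$.

\subsection{Relation to previous works}

The theorems of Ekholm and Smith \cite{ES1,ES2} concern the manifold being immersed and not the isotopy class.
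In dimension two, Dimitroglou Rizell proved classification results for Lagrangians near the Whitney sphere \cite{DR2}, and found a knotted sphere with one chord in $J^1S^2$ \cite{DR1}.
To our knowledge no exotic Whitney sphere in $\rr^{2n+1}$ was previously known.

Tubes were introduced by Waldhausen \cite{Wa}.
Their connection with generating functions is developed in \cite{Kr2,ACGK}, and \'Alvarez-Gavela, Igusa and Sullivan \cite{AIS} used them to distinguish Legendrians which may have many chords.
The closest work to ours is OpenAI's counterexample to the nearby Lagrangian conjecture in $T^*(S^9\times S^{N-1})$ \cite{OAI}.
We take two ideas from it.
One is to separate the sheets of a Legendrian by a rapidly varying scale factor; Proposition \ref{prop:realize} extends this from a product with a round sphere to more general bundles.
The other is to use the tube at infinity as the obstruction; Proposition \ref{prop:obstruction} is a version of this, with a different proof.

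The use of periodic families to produce homotopy spheres which are twisted in only some directions follows Crowley and Schick \cite{CrS}.
The condition we put on the fibers is a relative of Weiss's Morse perfection \cite{We}.
The odd torsion in the $K$-theory of the sphere was described in terms of stunted projective spaces by Rognes \cite{Ro} and by Blumberg and Mandell \cite{BM}, building on \cite{BHM}.
Section \ref{sec:ktheory} rests on the same circle of ideas.

\subsection{Possible generalizations}

We do not treat every large dimension, and we have not estimated $t(p)$.
The method says nothing about small $n$.
Proposition \ref{prop:general} applies to any periodic family on a $K$-acyclic complex, so further nonzero products with $\alpha_1$ would give further dimensions.
We also do not determine how many exotic Whitney spheres there are in a given dimension.

\subsection{Outline of paper}

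Section \ref{sec:tubes} sets up tubes and proves the obstruction.
Section \ref{sec:realize} constructs Legendrians without chords from suitable bundles, and Section \ref{sec:smoothing} constructs the bundles.
Section \ref{sec:ktheory} contains the homotopy theory and can be read independently.
The pieces are put together in Section \ref{sec:proofs}.
The density count is in the appendix.

\section{Tubes and generating functions}\label{sec:tubes}

\subsection{Tubes}

Call a $C^1$ function $g:\rr^N\to\rr$ \textit{regular} if $g(rw)=r^2g(w)$ for $r>0$ and $g$ has no critical point other than $0$.
Equivalently, $0$ is a regular value of the restriction of $g$ to the unit sphere.
Regular functions form an open subset of $C^1(S^{N-1})$.
Hence compact families of them, and homotopies of such families, can be taken to be smooth away from $w=0$.
The \textit{domain} of $g$ is $\{g\leq0\}\cap S^{N-1}$.
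The regular functions with a given domain form a convex set, so a fiberwise isotopy of domains gives a homotopy of functions.
The converse holds by isotopy extension.

\begin{definition}
Let $Q_{k,l}$ be the standard quadratic form with $k$ negative and $l$ positive squares.
Let $\tubes_{k,l}$ be its path component in the space of regular functions.
The \textit{space of tubes} $\tubes$ is the homotopy colimit of the $\tubes_{k,l}$ under addition of squares of new variables.
\end{definition}

The nondegenerate quadratic forms define a map $BO\to\tubes$.
Let $\sph$ be the sphere spectrum and $\Wh$ the cofiber of the unit $\sph\to K(\sph)$.
Let $BG=BGL_1(\sph)$ be the classifying space for stable spherical fibrations.

\begin{theorem}[Waldhausen \cite{Wa}, \cite{WJR}; B\"okstedt \cite{Bo}]\label{thm:waldhausen}
There is a fibration sequence
\[
\Omega^{\infty+1}\Wh\xrightarrow{\ \tau\ }\tubes\longrightarrow BG.
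\]
Its connecting homomorphism $\pi_{n+1}BG\to\pi_{n+1}\Wh$ is induced, up to sign, by the natural map $BGL_1(\sph)\to\Omega^\infty K(\sph)$.
The map $BO\to\tubes$ is a rational equivalence.
\end{theorem}

For the description of Waldhausen's space by homogeneous functions, see \cite[Section 3.6]{AIS} and \cite[Section 2]{OAI}.
Since $\pi_nBO$ is $0$, $\zz/2$ or $\zz$, the last statement of the theorem shows that
\begin{equation}\label{eq:notorsion}
\text{the image of $\pi_nBO\to\pi_n\tubes$ has no nonzero element of odd order.}
\end{equation}

\subsection{Generating functions}

A \textit{generating function} is a smooth function $F:S^n\times\rr^N\to\rr$ such that $0$ is a regular value of $\nabla_wF$.
It \textit{generates} a Legendrian submanifold $\Lambda\subset J^1S^n$ if $(x,w)\mapsto(x,d_xF,F)$ maps $\{\nabla_wF=0\}$ diffeomorphically onto $\Lambda$.
It is \textit{tame} if there are $a>0$ and a compact set $C$ such that $(x,w)\mapsto(x,F(x,w))$ restricts to fibrations
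\[
\{|F|\geq a\}\to S^n\times\{|z|\geq a\},\qquad \{|F|\leq a\}\setminus C\to S^n\times[-a,a].
\]

\begin{theorem}[Chekanov; see {\cite[Theorem 4.1.1]{EG}}]\label{thm:chekanov}
Suppose that a tame function $F$ generates $\Lambda$ and that $\Lambda'$ is Legendrian isotopic to $\Lambda$.
Then there is a nondegenerate quadratic form $Q$ in additional variables such that $\Lambda'$ is generated by a function equal to $F\oplus Q$ outside a compact set.
\end{theorem}

The version in \cite[Section 2]{CS} gives a tame path of generating functions.
Such a path becomes constant outside a compact set after a fiberwise isotopy, which gives the form stated here.

\begin{definition}
A tame generating function $F$ has \textit{tube} $g:S^n\to\tubes_{k,l}$ if $\nabla_wF(x,w)-\nabla g_x(w)$ is bounded on $S^n\times\rr^{k+l}$.
\end{definition}

\subsection{The obstruction}

\begin{proposition}\label{prop:obstruction}
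Suppose that $F$ has tube $g$ and generates a Legendrian which is Legendrian isotopic to the zero section.
Then $g:S^n\to\tubes$ is freely homotopic to a map which factors through $BO$.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:chekanov} we may assume that $F$ generates the zero section.
Then each $F(x,\cdot)$ has exactly one critical point, and it is nondegenerate.
Let $k$ be its index, $Q_x$ its Hessian form, and $E\to S^n$ the bundle of negative eigenspaces.
The critical value is $0$.
After adding positive squares we may assume that $N\geq2k+n+3$.

The first step is to make $F$ homogeneous at infinity.
Choose a smooth family $g'$ within $\eta$ of $g$ in $C^1(S^{N-1})$.
Let $\chi$ be a cutoff function which is $0$ on $[0,1]$ and $1$ on $[2,\infty)$, and put
\[
f_x=(1-\chi(|w|/R))F(x,\cdot)+\chi(|w|/R)g'_x.
\]
We have $F-g=O(1+|w|)$.
Hence $\nabla f_x-\nabla g_x=O(1+\eta|w|)$ on $\{|w|\geq R\}$, while $|\nabla g_x|\geq c|w|$ for some $c>0$.
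For small $\eta$ and large $R$ there are no new critical points.
Rename $g'$ as $g$, so that $f_x=g_x$ outside a fixed ball.

The second step is to homogenize with one more variable.
For $a\in\rr$ define
\[
H_{x,a}(w,s)=
\begin{cases}
s^2\bigl(f_x(w/s)-a\bigr)& s>0,\\
g_x(w)-s^2& s\leq0.
\end{cases}
\]
Near a point $(w,0)$ with $w\neq0$ the first expression equals $g_x(w)-as^2$.
Thus $H_{x,a}$ is $C^1$ and homogeneous of degree two.
A nonzero critical point must have $s>0$, $\nabla f_x(w/s)=0$ and $f_x(w/s)=a$.
So $H_{x,a}$ is regular for $a\neq0$.

The functions $(1-\lambda)f_x+\lambda g_x$, for $0\leq\lambda\leq1$, have uniformly bounded critical values.
When $|a|$ is large we can therefore deform $f_x$ to $g_x$ in the formula and stay among regular functions.
It follows that
\begin{itemize}
\item for $a>0$ the family $H_{x,a}$ is homotopic to $g_x(w)-s^2$;
\item for $a<0$ it is homotopic to $g_x(w)+s|s|$.
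\end{itemize}
The last family is homotopic to the constant family $s\sqrt{|w|^2+s^2}$.
Indeed, along the linear homotopy the $s$-derivative is positive away from the origin at all positive times.
The domain of this constant family is a hemisphere $\Delta\subset S^N$.

The third step is to cross $a=0$.
The zero level of $H_{x,0}$ on $S^N$ contains one critical point.
In the chart $s>0$ the function is $f_x(w)/(1+|w|^2)$, so this point is nondegenerate with negative bundle $E$.
Choose a smooth family $h_x$ on $S^N$ which is $C^1$-close to $H_{x,0}$ and agrees with it near this point.
For small $\epsilon>0$, linear interpolation joins $h_x\mp\epsilon$ to $H_{x,\pm\epsilon}$ through functions with regular zero level.
Thus $\{h_x\leq\epsilon\}$ is a family of domains representing $g_x-s^2$.
Also, after a fiberwise ambient isotopy, we may assume that $\{h_x\leq-\epsilon\}=\Delta$ for all $x$.

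By the parametrized Morse lemma, $\{h_x\leq\epsilon\}$ is obtained from $\Delta$ by attaching a handle.
Up to fiberwise isotopy, this means adding a tubular neighborhood of the descending disc and rounding corners.
Tubular neighborhoods and roundings are unique up to fiberwise isotopy.
So the family of domains is determined by the fiberwise isotopy class of a neat embedding of the disc bundle $D(E)$ in $S^n\times(S^N\setminus\Int\Delta)$.
Since $N\geq2k+n+3$, any two such embeddings are homotopic as maps of pairs, and hence fiberwise isotopic by general position.

Now apply the second and third steps with $f_x=g_x=Q_x$.
The bundle $E$ is the same, so we get an isotopic family of domains.
Therefore $g_x-s^2$ is homotopic to the family of quadratic forms $Q_x-s^2$.
\end{proof}

\section{Legendrians without Reeb chords}\label{sec:realize}

Write $S^n=\rr^n\cup\{\infty\}$, and let $X^+$ denote the one point compactification of $X$.

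\begin{definition}\label{dfn:region}
A \textit{fibered region of rank $N$} in $\rr^n$ consists of
\begin{itemize}
\item open sets $\Omega\subset\rr^n$ and $B\subset\rr^k$, with $k\geq1$,
\item a proper smooth submersion $\pi:\Omega\to B$, and
\item a smooth map $u:\Omega\to\rr^N$ such that, for every $\xi\neq0$, the restriction of $\langle\xi,u\rangle$ to each fiber of $\pi$ has $0$ as a regular value.
\end{itemize}
Its \textit{collapse map} is the composite $c:S^n\to\Omega^+\to B^+$.
\end{definition}

\begin{proposition}\label{prop:realize}
Suppose given a fibered region of rank $N=2m$ and a based map $g:B^+\to\tubes_{m,m}$.
Then there is a tame generating function $F$ on $S^n\times\rr^N$ such that
\begin{itemize}
\item $F(x,\cdot)=Q_{m,m}$ for $x$ outside a compact subset of $\Omega$,
\item $F$ has a tube which is based homotopic to $g\circ c$, and
\item $F$ generates an embedded Legendrian without Reeb chords.
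\end{itemize}
\end{proposition}

\begin{proof}
Write $Q=Q_{m,m}$.
After a small homotopy, $g_b(w)$ is smooth for $w\neq0$ and equals $Q$ for $b$ outside a compact set $B_0\subset B$.
Put $f_b=\chi g_b+(1-\chi)Q$, where $\chi(w)$ vanishes near $0$ and is $1$ for $|w|\geq1$.
Then $f_b(w)$ is smooth, and there is a constant $C_0$ with
\begin{equation}\label{eq:bounds}
|w|\leq C_0\bigl(1+|\nabla f_b(w)|\bigr),\qquad |\partial_{b_1}\nabla f_b(w)|\leq C_0(1+|w|).
\end{equation}
Translate $B$ so that the first coordinate $b_1$ is nonnegative on $B_0$.
Let $\lambda$ be a compactly supported function on $B$ which is $1$ near $B_0$.
For a large number $R$ define, with $b=\pi(x)$,
\[
F(x,w)=f_b(w)-\lambda(b)e^{Rb_1}\langle u(x),w\rangle,\qquad x\in\Omega,
\]
and extend by $Q$ outside $\Omega$.
This is smooth because $\pi$ is proper.

The difference $\nabla_wF-\nabla g_{c(x)}$ is bounded.
Outside a compact set, $|\nabla_wF|$ is bounded below by a multiple of $|w|$, and $|d_xF|=O(|w|^2)$.
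So vector fields on $S^n$, and $\partial_z$, have lifts along $(x,F)$ of at most linear growth there.
The level sets with $|F|\leq a$ are fiberwise transverse to a sufficiently large sphere, so the lifts can be made tangent to it.
Integrating them shows that $F$ is tame.

It remains to show that $0$ is a regular value of $\nabla_wF$, and that distinct critical points of $F(x,\cdot)$ have different values of $d_xF$.
If $x\notin\pi^{-1}(B_0)$, there is only one critical point and it is nondegenerate.
So let $x\in\pi^{-1}(B_0)$, and put $\rho=e^{Rb_1}\geq1$.
Below, $C$ denotes constants independent of $x$ and $R$.
A critical point satisfies $\nabla f_b(w)=\rho u(x)$, so $|w|\leq C\rho$.
By \eqref{eq:bounds},
\begin{equation}\label{eq:lip}
|\partial_{b_1}\nabla f_b|\leq C\rho\quad\text{on a ball containing all the critical points.}
\end{equation}

Fix a vector field $X$ on $\Omega$ lifting $\partial_{b_1}$.
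We claim that for large $R$ there is no $\xi\neq0$ such that, at $x$,
\begin{equation}\label{eq:bad}
d\langle\xi,u\rangle=0\ \text{ on }\ker d\pi,\qquad |X\langle\xi,\rho u\rangle|\leq C\rho|\xi|.
\end{equation}
By Definition \ref{dfn:region} and compactness of $\pi^{-1}(B_0)$, the first condition implies $|\langle\xi,u\rangle|\geq c_0|\xi|$ for a fixed $c_0>0$.
But
\[
X\langle\xi,\rho u\rangle=\rho\bigl(R\langle\xi,u\rangle+\langle\xi,Xu\rangle\bigr).
\]
Hence the second condition bounds $R$, which proves the claim.

Suppose that the derivative of $\nabla_wF$ is not surjective at a critical point $(x,w)$.
Take $\xi\neq0$ orthogonal to its image.
Differentiating along $\ker d\pi$ and along $X$, and using \eqref{eq:lip}, gives \eqref{eq:bad}.
Next suppose that $w\neq w'$ are critical points with $d_xF(x,w)=d_xF(x,w')$, and put $\xi=w-w'$.
Evaluating on $\ker d\pi$ gives the first condition in \eqref{eq:bad}.
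Evaluating on $X$ gives
\[
X\langle\xi,\rho u\rangle=\partial_{b_1}f_b(w)-\partial_{b_1}f_b(w'),
\]
and the second condition follows from \eqref{eq:lip}.
Both cases contradict the claim.
\end{proof}

\section{Fibered regions from smoothing theory}\label{sec:smoothing}

Let $\Top(r)$ be the group of homeomorphisms of $\rr^r$ fixing $0$.
A smooth structure on a manifold determines a \textit{linearization} of its tangent microbundle, that is, a vector bundle with a microbundle isomorphism to it.
We use two facts from smoothing theory.
For the first see Essays I and IV of \cite{KS}.
For the second, which is the parametrized theory underlying Morlet's theorem, see Essay V of \cite{KS} and \cite{BL}.

\begin{theorem}\label{thm:smoothing}
\leavevmode
\begin{enumerate}
\item Two smooth structures on a manifold without boundary of dimension at least $5$ are isotopic if their linearizations are stably concordant.
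\item Let $P$ be a compact smooth manifold, possibly with corners, let $P_0\subset P$ be closed, and let $m\geq5$.
Let $\Phi:P\times\rr^m\to\Top(m)$ equal the identity near $P_0\times\rr^m$ and outside a compact set.
Then $P\times\rr^m$ has a smooth structure, standard near $P_0\times\rr^m$ and outside a compact set, for which the projection to $P$ is a submersion.
The structure can be chosen so that the linearization of the vertical tangent microbundle is concordant, relative to these regions, to the standard one twisted by $\Phi$.
\end{enumerate}
\end{theorem}

Let $W$ be a finite connected based complex, and let $\phi:W\to\Top(r)$ be a based map, with $r\geq1$.
The action on $S^r=(\rr^r)^+$ gives a stable map $W_+\to\sph$.
Under the stable splitting $W_+\simeq\sph\vee W$ it has the form $1+\bar\phi$, where $\bar\phi:W\to\sph$.

Choose a compact smooth codimension zero submanifold $A\subset\rr^\ell$ with a homotopy equivalence $A\to W$, and put $B=\Int A\times\rr^r$.
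Then $B^+=(A/\partial A)\wedge S^r$.
For any spectrum $Z$, Atiyah duality identifies $[B^+,\Omega^\infty Z]$ with $\pi_{\ell+r}(A_+\wedge Z)$.
In particular, using the stable splitting, a class $\omega\in\pi_{\ell+r}(W\wedge Z)$ determines a map
\[
\omega^\vee:B^+\to\Omega^\infty Z.
\]

\begin{proposition}\label{prop:region}
Let $d\geq N+\max(r,5)$, and let $\psi:\Sigma^dW\to W$ be a based map.
Then there is a fibered region of rank $N$ in $\rr^{\ell+r+d}$, with base $B$, whose collapse map satisfies
\begin{equation}\label{eq:collapse}
\omega^\vee\circ c=\pm\bigl((\bar\phi\circ\psi)\wedge1_Z\bigr)\circ\Sigma^d\omega\ \in\ \pi_{\ell+r+d}Z
\end{equation}
for all $Z$ and all $\omega\in\pi_{\ell+r}(W\wedge Z)$.
\end{proposition}

\begin{proof}
Let $u_0:S^d\to\rr^N$ be given by the first $N$ coordinates of $\rr^{d+1}$.
Every nonzero linear combination of them has $0$ as a regular value.
Put $m=d-N$.
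Choose an embedded copy of $D^N\times\rr^m$ in $S^d$ on which $u_0$ is the projection to a small disc $D^N\subset\rr^N$.
Consider the map
\[
\Phi:A\times S^d\to W\wedge S^d\xrightarrow{\psi}W\xrightarrow{\phi}\Top(r).
\]
After precomposing with a degree one map of $S^d$, we may assume that $\Phi(a,s)$ is the identity for $s$ outside a small ball in the interior of $D^N\times\rr^m$.

Let $\Omega=\Int A\times S^d\times\rr^r$.
The standard tubular neighborhood of $S^d\subset\rr^{d+r}$ makes it an open subset of $\rr^{\ell+r+d}$.
We define two further smooth structures on it.

Let $\mathcal S_1$ be the image of the standard structure under the homeomorphism
\[
h(a,s,y)=(a,s,\Phi(a,s)y).
\]
Its linearization is the standard one twisted by $\Phi$ on the summand $\rr^r$.
To see this, write $x=(a,s)$.
The germ of $h$ at $(x,y)$, with the last coordinate centered, is $(x',y')\mapsto(x',\Phi(x')y'-\Phi(x)y)$.
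Let $x_t$ be the short geodesic from $x$ to $x'$.
The germs
\[
(x',y')\mapsto\bigl(x',\ \Phi(x_t)(y'-y+ty)-\Phi(x)(ty)\bigr),\qquad0\leq t\leq1,
\]
deform it to $(x',\Phi(x)(y'-y))$.

To define $\mathcal S_2$, regard $\Phi$ as a map to $\Top(m)$.
Apply Theorem \ref{thm:smoothing}(2) with $P=A\times D^N$ and $P_0=A\times\partial D^N$.
Extend by the standard structure to $A\times S^d$, restrict to the interior, and multiply by $\rr^r$.
For $\mathcal S_2$ the projection $\mathrm{pr}:\Omega\to B$ is a proper submersion and $u_0$ is smooth.
On the part of a fiber where the structure has changed, $u_0$ is a submersion.
On the remaining part nothing has changed.
So $(\mathrm{pr},u_0)$ satisfies the conditions of Definition \ref{dfn:region} with respect to $\mathcal S_2$.

Both linearizations are stably the standard one twisted by $\Phi$.
By Theorem \ref{thm:smoothing}(1) there is a diffeomorphism $\kappa:(\Omega,\mathcal S_1)\to(\Omega,\mathcal S_2)$ which is isotopic to the identity through homeomorphisms.
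Then $\pi=\mathrm{pr}\circ\kappa\circ h$ and $u=u_0\circ\kappa\circ h$ form a fibered region for the standard structure.
Its collapse map is homotopic to that of $\mathrm{pr}\circ h$.

The latter collapse map factors as
\[
S^\ell\wedge S^{d+r}\longrightarrow(A/\partial A)\wedge A_+\wedge S^d_+\wedge S^r\longrightarrow(A/\partial A)\wedge S^r.
\]
The first map is the smash product of the Atiyah duality map and the Pontryagin--Thom map of $S^d$.
The second is the action of $A\times S^d$ on $S^r$ through $\Phi$.
Stably this action is the sum of the constant map $1$ and the composite $(A\times S^d)_+\to\Sigma^dW\to\sph$ given by $\bar\phi\circ\psi$.
The constant term contributes zero, because the standard framing of $S^d$ bounds.
The Pontryagin--Thom map has degree one on the top cell.
Therefore $c$ is dual to $\Sigma^dA_+\to\Sigma^dW\xrightarrow{\bar\phi\psi}\sph$, which gives \eqref{eq:collapse}.
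\end{proof}

\section{Classes in the $K$-theory of the sphere}\label{sec:ktheory}

Fix a prime $p\geq5$ and an integer $1\leq j\leq p-3$, and put $i=p-2-j$.
Thus $1\leq i\leq p-3$.
In this section $\THH$ and $\TC$ are $p$-completed, and $\crc$ is the circle group.
Recall that $\pi_k\sph_p=0$ for $0<k<2p-3$, and that $\pi_{2p-3}\sph_p\cong\zz/p$ is generated by $\alpha_1$.

\subsection{A coefficient of the Chern character}

For a connective ring spectrum $R$ the cyclotomic trace gives a natural map
\[
\tr:K(R)\to\TC(R)\to\THH(R)^{h\crc}.
\]
For $R=\sph$ the circle action is trivial, and the target is the function spectrum $F(\CP^\infty_+,\sph_p)$.

Let $b\in\pi_2\Sigma^\infty\CP^\infty_+$ be the reduced class of $\CP^1$.
Its Pontryagin power $b^k$ has Hurewicz image $k!$ times a generator.
In particular $1,b,\ldots,b^i$ split $\Sigma^\infty\CP^i_+$ as a wedge of spheres at $p$.
Let
\[
\ev:F(\CP^\infty_+,\sph_p)\to\Sigma^{-2i}\sph_p
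\]
be restriction along $b^i$.
It factors through $F(\CP^i_+,\sph_p)$.
Since $b^i$ is reduced, $\ev\circ\tr$ vanishes on the unit.
Hence it extends to a map
\[
\ch:\Wh\to\Sigma^{-2i}\sph_p.
\]

\begin{lemma}\label{lemma:units}
If $n\geq2p$, then $\ch$ vanishes on the image of $\pi_{n+1}BG\to\pi_{n+1}\Wh$.
\end{lemma}

\begin{proof}
Let $R=\Sigma^\infty(\Omega S^{n+1})_+$, and let $\kappa\in\pi_{n+1}K(R)$ be the class of the tautological map $S^{n+1}\to BGL_1(R)$.
An element of $\pi_{n+1}BG$ determines a ring map $R\to\sph$, and its image in $\pi_{n+1}K(\sph)$ is the image of $\kappa$.

We suppress $p$-completion for the rest of the proof.
The $\crc$-spectrum $\THH(R)$ is $\Sigma^\infty(LS^{n+1})_+$, where $L$ denotes free loops.
It splits as $\sph\vee I$, with $I$ the fiber of the augmentation.
The augmentation kills $\kappa$, so $\tr(\kappa)\in\pi_{n+1}I^{h\crc}$.
Below degree $2n$ the homology of $I$ has one generator in degree $n$ and one in degree $n+1$.
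The circle action takes the first to the second, because the composite $\crc\times S^n\to LS^{n+1}\to S^{n+1}$ has degree $\pm1$.
So there is an equivariant map $\crc_+\wedge S^n\to I$ with $(2n-1)$-connected cofiber.

For a $\crc$-spectrum $Y$ put $Y^{(i)}=F(S^{2i+1}_+,Y)^{h\crc}$.
This functor lowers connectivity by at most $2i$, and for a trivial action it gives $F(\CP^i_+,Y)$.
Since $2n-1-2i\geq n+1$, the restriction of $\tr(\kappa)$ to $I^{(i)}$ lifts to $(\crc_+\wedge S^n)^{(i)}$.

Every equivariant map $\crc_+\wedge S^n\to\sph$ factors through the projection to $S^n$ with the trivial action.
Hence the image of $\tr(\kappa)$ in $\pi_{n+1}F(\CP^i_+,\sph)$ comes from $\pi_{n+1}F(\CP^i_+,S^n)$.
This group is the sum of the $\pi_{2k+1}\sph_p$ for $0\leq k\leq i$.
It vanishes because $2i+1<2p-3$.
\end{proof}

\subsection{A class in topological cyclic homology}

\begin{lemma}\label{lemma:zeta}
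There is a class $\zeta\in\pi_{2j+1}\TC(\sph)$ whose image in $F(\CP^\infty_+,\sph_p)$ is sent by $\ev$ to a nonzero multiple of $\alpha_1$.
\end{lemma}

\begin{proof}
By \cite{NS}, $\TC(\sph)$ is the fiber of $\varphi-\can$, a map from $\sph_p^{h\crc}$ to the $p$-completion of $\sph^{t\crc}$.
The Frobenius of the sphere is the composite $\sph\to\sph^{hC_p}\to\sph^{tC_p}$.
Therefore $\varphi=\can\circ P$, where $P$ is the self-map of $F(\CP^\infty_+,\sph_p)$ induced by the $p$th power map of $\CP^\infty$.
Also, $\can$ vanishes on the image of the norm map $\Sigma\CP^\infty_+\to\sph_p^{h\crc}$.

Let $\nu\in\pi_{2j+1}\sph_p^{h\crc}$ be the norm of $b^j$.
We first show that $\ev(\nu)\neq0$.
The composite of the norm with restriction to $F(\CP^i_+,\sph)\simeq\Sigma^2\CP^{-1}_{-i-1}$ is the suspension of the last map in the cofiber sequence of stunted projective spectra
\[
\CP^\infty_{-i-1}\to\CP^\infty_+\to\Sigma\CP^{-1}_{-i-1};
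\]
see \cite[Section 16]{GM}.
If the restriction of $\nu$ were zero, then $b^j$ would lift $p$-adically to $\pi_{2j}\CP^\infty_{-i-1}$.
The mod $p$ cohomology class $x^j$ would then be nonzero on a spherical class, since $j!$ is a unit.
This is impossible, because
\[
\mathcal P^1x^{-i-1}=-(i+1)x^{p-2-i}=-(i+1)x^j
\]
and $i+1$ is a unit.
So $\nu$ has nonzero image in
\[
\pi_{2j+1}F(\CP^i_+,\sph_p)=\bigoplus_{k=0}^i\pi_{2j+1+2k}\sph_p.
\]
Only the summand $k=i$ is nonzero, and it is $\pi_{2p-3}\sph_p$.
Hence $\ev(\nu)$ is a nonzero multiple of $\alpha_1$.

Since $\pi_{2j+1}\sph_p=0$, the class $\nu$ lies in the reduced summand $F(\CP^\infty,\sph_p)$.
On this summand $1-P$ is an equivalence, because it has degree $1-p^k$ on the cell of dimension $2k$.
Put $\bar\zeta=(1-P)^{-1}\nu$.
Then
\[
(\can-\varphi)\bar\zeta=\can(1-P)\bar\zeta=\can(\nu)=0,
\]
so $\bar\zeta$ lifts to a class $\zeta\in\pi_{2j+1}\TC(\sph)$.
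The $p$th power map sends $b^i$ to $p^ib^i$.
Thus $\ev(\bar\zeta)=(1-p^i)^{-1}\ev(\nu)$.
\end{proof}

\subsection{Periodic families}

\begin{definition}\label{dfn:family}
A \textit{$K$-acyclic periodic family} consists of
\begin{itemize}
\item a finite spectrum $V$ with $p$-power torsion homology and $KU_*V=0$, and
\item maps $\iota:\sph\to V$, $v:\Sigma^eV\to V$ and $q:V\to S^h$, with $e>0$.
\end{itemize}
Its \textit{members} are the classes $\theta_t=qv^t\iota\in\pi_{te-h}\sph$.
\end{definition}

We use the Smith--Toda complexes \cite{Sm,To}, with $\iota$ the bottom cell and $q$ the projection to the top cell.
They are $K$-acyclic because $V(1)$ is the cofiber of the Adams map and $V(2)$ is built from two copies of $V(1)$.

\begin{theorem}\label{thm:products}
\leavevmode
\begin{enumerate}
\item Let $p\geq5$, $V=V(1)$, $e=2(p^2-1)$ and $h=2p$.
The members $\beta_t$ satisfy $\alpha_1\beta_t\neq0$ if $t\not\equiv0,-1\pmod p$.
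\item Let $p\geq7$, $V=V(2)$, $e=2(p^3-1)$ and $h=2p^2+2p-1$.
The members $\gamma_t$ satisfy $\alpha_1\gamma_t\neq0$ if $t\not\equiv0,\pm1\pmod p$.
\end{enumerate}
\end{theorem}

The first statement is due to Miller, Ravenel and Wilson \cite[Section 2]{MRW}.
The product is nonzero on the $3$-line of the Adams--Novikov spectral sequence, which no differential can reach.
The second is due to Kato and Shimomura \cite{KaS}.

\begin{lemma}\label{lemma:lift}
For $V$ as in Definition \ref{dfn:family}, the trace $\pi_k(V\wedge K(\sph))\to\pi_k(V\wedge\TC(\sph))$ is an isomorphism for all large $k$.
\end{lemma}

\begin{proof}
By Dundas's theorem \cite{Du}, the $p$-completed traces for $\sph$ and for $\zz$ have the same fiber.
The spectra $K(\zz)_p$ and $\TC(\zz)$ agree with their $K(1)$-localizations in high degrees.
For $K(\zz)$ this is the Quillen--Lichtenbaum conjecture, a consequence of \cite{Vo}.
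For $\TC(\zz)$ it follows from the computation in \cite{BoM}.
The smash product of $V$ with a $K(1)$-local spectrum is zero.
Since $V$ is finite, the homotopy groups of $V\wedge K(\zz)$ and $V\wedge\TC(\zz)$ therefore vanish in high degrees.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{A knotted zero section}

\begin{proposition}\label{prop:general}
Fix a $K$-acyclic periodic family at a prime $p\geq5$, and let $1\leq j\leq p-3$.
Suppose that $t$ is sufficiently large and $\alpha_1\theta_t\neq0$, and put $n=te-h+2j$.
Then there is a tame generating function $F$ over $S^n$ such that
\begin{itemize}
\item $F$ equals a fixed form $Q_{m,m}$ over a neighborhood of $\infty$,
\item $F$ generates an embedded Legendrian without Reeb chords, and
\item the tube of $F$ represents a nonzero element of $p$-power order in $\pi_n\tubes$.
\end{itemize}
\end{proposition}

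\begin{proof}
We write $t=t_0+t_1+t_2$.
The numbers $t_0$ and $t_1$ will be fixed first, so that the number of auxiliary variables does not depend on $t_2$.

By the Freudenthal theorem, for large $t_0$ the spectrum $\Sigma^{t_0e-h}V$ is the suspension spectrum of a finite simply connected complex $W$, and $v$ desuspends to a map $\Sigma^eW\to W$.
Fix such a $t_0$.
Let $\bar\phi:W\to\sph$ be the stable map $qv^{t_0}$, and regard $1+\bar\phi$ as a based map $W\to G$.
Away from $2$ the space $G/\Top$ is equivalent to $BO$ by Sullivan's theorem \cite[Chapter 4]{MM}.
Since $W$ is $K$-acyclic and its reduced homology is odd torsion, every map $W\to G/\Top$ is null.
Hence $1+\bar\phi$ lifts to $\Top$.
By compactness it lifts to a map $\phi:W\to\Top(r)$ for all large $r$.
Choose $A\subset\rr^\ell$ as in Section \ref{sec:smoothing}.

Next fix $t_1$ so large that $\phi$ is defined for
\[
r=(t_0+t_1)e-h+2j-\ell,
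\]
and so that, by Lemma \ref{lemma:lift}, the class
\[
v^{t_1}\iota\wedge\zeta\in\pi_{t_1e+2j+1}(V\wedge\TC(\sph))
\]
lifts to $V\wedge K(\sph)$.
The image of a lift in $V\wedge\Wh$ is a class
\[
\omega\in\pi_{\ell+r}(W\wedge\Sigma^{-1}\Wh)
\]
of $p$-power order.
By Lemma \ref{lemma:zeta}, $(1\wedge\ch)\omega$ is a unit multiple of $v^{t_1}\iota\wedge\alpha_1$.
The space $B^+$ is a finite complex.
So the map $g=\tau\circ\omega^\vee:B^+\to\tubes$ can be deformed into some $\tubes_{m,m}$.
Put $N=2m$.

Now let $t_2$ be any integer with $d=t_2e\geq N+\max(r,5)$.
Note that $\ell+r+d=n$.
Proposition \ref{prop:region}, with $\psi=v^{t_2}$, gives a fibered region of rank $N$ in $\rr^n$.
Put $\sigma=\omega^\vee\circ c\in\pi_{n+1}\Wh$.
By \eqref{eq:collapse}, $\sigma$ has $p$-power order, and $\ch(\sigma)$ is a unit multiple of
\[
qv^{t_0}v^{t_2}v^{t_1}\iota\cdot\alpha_1=\pm\alpha_1\theta_t\neq0.
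\]
By Lemma \ref{lemma:units}, $\sigma$ is not in the image of $\pi_{n+1}BG$.
Hence $\tau_*\sigma\neq0$ by Theorem \ref{thm:waldhausen}.
Finally $\tau_*\sigma$ is the class of $g\circ c$, so Proposition \ref{prop:realize} gives the required function.
\end{proof}

Let $n$ be as in Theorem \ref{thm:main}.
By Theorem \ref{thm:products} the proposition applies.
Let $L_1\subset J^1S^n$ be the Legendrian it produces.
Each component of $L_1$ projects to a closed embedded exact Lagrangian in $T^*S^n$.
By \cite{Ab2,Kr1}, each component therefore maps to $S^n$ by a homotopy equivalence, and in particular surjectively.
There is only one point of $L_1$ over $\infty$.
So $L_1$ is connected and is a homotopy sphere.

To control the smooth structure we double the construction.
Take two translates of $F$ which differ from $Q_{m,m}$ over disjoint balls in $\rr^n$, and combine them into one function.
It generates a Legendrian $L\cong L_1\#L_1$ without Reeb chords.
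Its tube class is twice that of $F$, so it is still nonzero and of odd order.
These two properties are preserved by the action of $\pi_1\tubes$.
By Proposition \ref{prop:obstruction} and \eqref{eq:notorsion},
\begin{equation}\label{eq:knotted}
\text{$L$ is not Legendrian isotopic to the zero section.}
\end{equation}
This proves Theorem \ref{thm:chordfree}, except that $L$ is so far only a homotopy sphere.
We return to this point at the end.

\subsection{Inserting the knot into the Whitney sphere}

A \textit{long knot} is a Legendrian in $J^1\rr^n$ which agrees with the zero section outside a compact set.
It is \textit{trivial} if a compactly supported Legendrian isotopy takes it to the zero section.
By \eqref{eq:knotted}, the part $\Gamma$ of $L$ over $\rr^n$ is a nontrivial long knot.

A diffeomorphism $\varrho$ of $\rr^n$ and a nowhere zero function $\lambda$ define a contactomorphism
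\begin{equation}\label{eq:linear}
j^1f\longmapsto j^1\bigl((\lambda f)\circ\varrho^{-1}\bigr)
\end{equation}
of $J^1\rr^n$.
It preserves the zero section, so it takes nontrivial long knots to nontrivial long knots.
If $\lambda$ is constant it also preserves the absence of chords.
We may therefore assume that $\Gamma$ differs from the zero section only over the interior of a closed ball $D\subset\{0<|x|<1\}$.

Let $f=(1-|x|^2)^{3/2}$, and define contact embeddings over a neighborhood of $D$ by
\[
\mu_\delta(x,y,z)=(x,\delta y,\delta z),\qquad \Theta_0(x,y,z)=(x,y+df,z+f).
\]
Let $\Lambda_\delta$ be obtained from $\Lambda_0$ by replacing the part of the upper sheet of \eqref{eq:unknot} over $D$ with $\Theta_0\mu_\delta(\Gamma|_D)$.
The new piece has no chords to itself.
Since $df\neq0$ on $D$, for small $\delta>0$ its projection to $T^*\rr^n$ misses that of the lower sheet.
So $\Lambda_\delta$ is an embedded Legendrian diffeomorphic to $L$, and its only chord is the chord of $\Lambda_0$.
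A capping path can be chosen away from $D$, so the degree is still $n$.

We realize $\rr^{2n+1}$ as an open subset of the standard contact sphere $S^{2n+1}\subset\cc^{n+1}$, in such a way that $\Lambda_0$ is the usual model $S^{2n+1}\cap\rr^{n+1}$ of the unknot.

\begin{lemma}\label{lemma:based}
Suppose that $\Lambda\subset S^{2n+1}$ agrees with $\Lambda_0$ near a point $o\in\Lambda_0$ and is Legendrian isotopic to $\Lambda_0$.
Then there is such an isotopy which is constant near $o$.
\end{lemma}

\begin{proof}
Let $\Lambda^s$, $0\leq s\leq1$, be an isotopy from $\Lambda$ to $\Lambda_0$.
Choose a path of points $o_s\in\Lambda^s$ with $o_0=o_1=o$.
The group $U(n+1)$ acts transitively on pairs consisting of a point and a Legendrian plane at it.
So there is a path $U_s\in U(n+1)$, starting at the identity, which takes $(o,T_o\Lambda_0)$ to $(o_s,T_{o_s}\Lambda^s)$.
The element $U_1$ preserves the real span of $o$ and $T_o\Lambda_0$, and hence preserves $\Lambda_0$.
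Replacing $\Lambda^s$ by $U_s^{-1}\Lambda^s$, we may assume that every $\Lambda^s$ is tangent to $\Lambda_0$ at $o$.

Take a small Darboux chart at $o$ in which $\Lambda_0$ is the zero section.
In it $\Lambda^s$ is the graph of $j^1h_s$, with $h_s=O(|x|^3)$ and $h_0=h_1=0$.
Replace $h_s$ by $\chi(|x|/\epsilon)h_s$, where $\chi$ is $0$ on $[0,1]$ and $1$ on $[2,\infty)$.
For small $\epsilon$ the new graphs stay inside the chart, and we obtain the required isotopy.
\end{proof}

\begin{proposition}\label{prop:closed}
For small $\delta>0$, the Legendrian $\Lambda_\delta$ is not Legendrian isotopic to $\Lambda_0$.
\end{proposition}

\begin{proof}
The $\Lambda_\delta$ with small $\delta>0$ are isotopic to each other.
Suppose that they are isotopic to $\Lambda_0$, and choose a point $o$ on the lower sheet.
The Cayley transform identifies $(S^{2n+1}\setminus o,\Lambda_0\setminus o)$ with $J^1\rr^n$ and its zero section.
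Under this identification $\Theta_0$ becomes a contact embedding $\Theta=(X,Y,Z)$, defined near $D\times\{0\}$, which takes the zero section into the zero section.
By Lemma \ref{lemma:based}, the long knot obtained by extending $\Theta\mu_\delta(\Gamma|_D)$ by the zero section is trivial.
Hence so is the one obtained from $\mu_\delta^{-1}\Theta\mu_\delta(\Gamma|_D)$.

Since $Y$ and $Z$ vanish on the zero section, the family $\mu_\delta^{-1}\Theta\mu_\delta$ extends smoothly to $\delta=0$.
The limit is a fiberwise linear contact embedding covering $\varrho=X(\cdot,0,0)$.
Write $\Theta^*(dz-y\,dx)=\lambda\,(dz-y\,dx)$.
Along the zero section this gives $\partial_yZ=0$ and $\partial_zZ=\lambda$.
So the limit has the form \eqref{eq:linear}.
Since $D$ is a ball, $\varrho|_D$ extends to a diffeomorphism of $\rr^n$, and $\lambda|_D$ extends to a nowhere zero function.
Thus an image of $\Gamma$ under a map \eqref{eq:linear} is trivial, which is a contradiction.
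\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:chordfree}]
It remains to show that the homotopy sphere $L\cong\Lambda_\delta$ is standard.
Suppose first that $n$ is even.
Then $L$ has Euler characteristic $2$ and admits an exact Lagrangian immersion in $\cc^n$ with one transverse double point.
It is diffeomorphic to $S^n$ by the theorem of Ekholm and Smith quoted in the introduction.

In the second family, $j$ is even and so $n\equiv1\pmod4$.
In these dimensions Abouzaid \cite{Ab1} proved that a Lagrangian homotopy sphere in $T^*S^n$ bounds a parallelizable manifold.
So $L_1$ lies in $bP_{n+1}$, which has order at most $2$ \cite{KM}.
Hence $L\cong L_1\#L_1\cong S^n$.
\end{proof}

\appendix

\section{Density of the set of dimensions}\label{sec:density}

In this section we prove Corollary \ref{cor:density}.
The statement for odd $n$ follows by taking $p=7$ in Theorem \ref{thm:main}.
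For even $n$ we let the prime vary.

For a prime $p\geq5$, let $E_p$ be the set of positive integers $m$ such that $p^2-1$ divides $m+s$ for some $3\leq s\leq p-1$.
It is periodic, with density
\[
\delta_p=\frac{p-3}{p^2-1}<\frac1p.
\]
Taking $j=p-s$, Theorem \ref{thm:main} applies to $n=2m$ for all $m\in E_p$ outside a set of density at most $2/p^2$.

For primes $p<q$ write
\[
g=\gcd(p^2-1,q^2-1),\qquad p^2-1=ga,\qquad q^2-1=gb.
\]
An element of $E_p\cap E_q$ determines a pair $(s,s')$ with $s\equiv s'\pmod g$.
There are at most $(p-3)(1+(q-3)/g)$ such pairs.
Each gives one residue class modulo $(p^2-1)(q^2-1)/g$.
Hence
\begin{equation}\label{eq:pairs}
\operatorname{density}(E_p\cap E_q)\leq\delta_p\delta_q+\frac1{pb}.
\end{equation}

\begin{lemma}\label{lemma:sum}
The sum of $1/(pb)$ over all pairs of primes $5\leq p<q$ converges.
\end{lemma}

\begin{proof}
It suffices to show that the pairs with $X\leq q<2X$ contribute $O(X^{-1/4+\epsilon})$.
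Since $p^2>g$, we have $1/p<1/\sqrt g=O(\sqrt b/X)$.

First consider the pairs with $b\leq\sqrt X$.
We have $a<b$ and $bp^2-aq^2=b-a$.
For given $a$ and $b$ this equation has $O(X^\epsilon)$ solutions with $p,q<2X$, by the standard bound for representations of a nonzero integer by a binary quadratic form \cite[Lemma 3.5]{VW}.
So these pairs contribute
\[
O\Bigl(X^\epsilon\sum_{b\leq\sqrt X}b\cdot\frac{\sqrt b}{X}\cdot\frac1b\Bigr)=O(X^{-1/4+\epsilon}).
\]

Now consider the pairs with $b>\sqrt X$.
By the divisor bound there are $O(X^{1+\epsilon})$ choices of $(q,b)$.
Each determines $g$, and $p$ lies in one of the $O(X^\epsilon)$ classes modulo $g$ whose square is $1$.
Since $\sqrt g<p<2X$, the sum of $1/p$ over these classes is $O(X^{2\epsilon}/\sqrt g)$.
Thus each $(q,b)$ contributes $O(X^{2\epsilon-1}b^{-1/2})$.
The total is $O(X^{-1/4+3\epsilon})$, and $\epsilon>0$ is arbitrary.
\end{proof}

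\begin{proof}[Proof of Corollary \ref{cor:density}]
Let $Z(m)$ be the number of primes $P<p<P'$ with $m\in E_p$.
This is a periodic function with mean $\mu=\sum_{P<p<P'}\delta_p$, and $\mu\to\infty$ as $P'\to\infty$.
By \eqref{eq:pairs} and Lemma \ref{lemma:sum}, its variance is at most $\mu+O(1)$.
Chebyshev's inequality shows that $\{Z=0\}$ has density $O(1/\mu)$.
Letting $P'\to\infty$, the set of $m$ for which Theorem \ref{thm:main} does not apply to $n=2m$ has upper density at most $\sum_{p>P}2/p^2$.
This tends to $0$ as $P\to\infty$.
\end{proof}

\end{document}
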